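\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algpseudocode}
\usepackage[numbers]{natbib}
\usepackage[colorlinks,linkcolor=magenta,citecolor=blue]{hyperref}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{assumption}{Assumption}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\Nor}{\mathcal N}
\newcommand{\Id}{\mathbf I}
\newcommand{\ent}{\mathsf h}
\newcommand{\vep}{\varepsilon}
\newcommand{\tO}{\tilde{\mathcal O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ket}[1]{|#1\rangle}

\title{\bf Quantum Gradient Tracking Methods with Near-Optimal Complexity
for Stochastic Non-Smooth Optimization}
\author{Claude}
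\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the minimization of a Lipschitz convex function in $d$ dimensions with
quantum access to stochastic gradients. The best known quantum algorithms reach
accuracy $\vep$ with $\tO(d\vep^{-1})$ or $\tO(d^{5/8}\vep^{-3/2})$ queries, while
the known lower bound for $d\lesssim\vep^{-2}$ is $\Omega(d^{1/2}\vep^{-1})$. We close
this gap. Our Quantum Gradient Tracking Method (QGTM) combines randomized smoothing
with gradient trackers that restart on dyadic time scales, and it uses
$\tO(d^{1/2}\vep^{-1})$ queries. Hence the quantum complexity of the problem is
$\tilde\Theta(\min\{d^{1/2}\vep^{-1},\vep^{-2}\})$ in every dimension. The bound
$\tO(d^{1/2}\vep^{-1})$ also holds with stochastic function values in place of
gradients. A variant, QGTM$^+$, finds a $(\delta,\vep)$-Goldstein stationary point of
a non-convex Lipschitz function with $\tO(d^{1/2}\delta^{-1}\vep^{-2})$ queries to
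either oracle, improving on the gradient-free bound
$\tO(d^{3/2}\delta^{-1}\vep^{-7/3})$.
\end{abstract}

\section{Introduction}
This paper concerns the stochastic optimization problem
\begin{equation}\label{eq:P}
\min_{x\in\X}\ f(x),
\end{equation}
where $f:\R^d\to\R$ is $L$-Lipschitz and is accessed through noisy gradients or noisy
function values that can be queried in superposition. We assume no smoothness. In our
main setting $f$ is convex and $\X$ is a compact convex set of diameter at most $R$.
We also treat non-convex $f$ with $\X=\R^d$. The bounds quoted in this section take
$L=R=1$.

Classically, the convex problem needs $\Theta(\vep^{-2})$ stochastic gradients, even in
one dimension~\citep{NY83}. Quantum queries do not help when the dimension is large
enough~\citep{GKNS21}. In lower dimensions one can use the multivariate mean estimator
of \citet{CHJ22}, which reaches Euclidean error $\vep$ with $\tO(\sqrt d/\vep)$ queries.
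Building on it, \citet{SZ23} gave algorithms for \eqref{eq:P} with
$\tO(d^{3/2}\vep^{-1})$ and $\tO(d^{5/8}\vep^{-3/2})$ queries. They also proved a lower
bound of $\Omega(\sqrt d/\vep)$ for $\vep\lesssim d^{-1/2}$, which matches only in constant
dimension. Later, \citet{MOSZ25} improved the first bound to $\tO(d\vep^{-1})$ by making
the estimation error isotropic. These are the best bounds known to us. They give no
speedup for $\vep^{-1}\le d\le\vep^{-2}$, although mean estimation has one in this range.

The loss has a simple source. Suppose a method takes $T$ steps and estimates each
gradient separately. Independent errors of size $\vep\sqrt T$ average out to $\vep$, and
obtaining $T$ such estimates costs $\sqrt{dT}/\vep$ queries. Accelerated randomized
smoothing has $T=d^{1/4}/\vep$ and cutting-plane methods have $T\approx d$, which gives
the two best bounds above. A similar loss is provably unavoidable in private optimization
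when each batch of gradients is privatized separately~\citep{MN25}.

For non-convex Lipschitz functions the usual target is a $(\delta,\vep)$-Goldstein
stationary point~\citep{ZLJSJ20}. Classical methods find one with
$\mathcal O(\delta^{-1}\vep^{-3})$ stochastic gradients~\citep{CMO23} or
$\mathcal O(d\delta^{-1}\vep^{-3})$ stochastic function values~\citep{KS24}; see
\citet{Kor26} for a lower bound with exact gradients. \citet{LGHL24} combined randomized
smoothing with quantum variance reduction and obtained
$\tO(d^{3/2}\delta^{-1}\vep^{-7/3})$ value queries.

These results leave a basic question open: \emph{Is stochastic non-smooth convex
optimization harder, for a quantum computer, than estimating a single mean?}
We show that it is not, up to logarithmic factors. Our method has some resemblance to the
decentralized method of \citet{LXDL23}. They smooth the objective, move the iterates
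along gradient trackers that are restarted periodically, and use a Lyapunov function
that adds squared tracking errors to the smoothed objective. We also smooth the objective, and we keep
one tracker for each time scale, where they have one for each network node. Our trackers
follow running sums of gradients, and our Lyapunov function has an additional entropy term.

\subsection{Contributions}
We propose the Quantum Gradient Tracking Method (QGTM) for convex problems and its
variant QGTM$^+$ for non-convex problems. Table~\ref{tab:res} compares them with earlier
work.

QGTM solves \eqref{eq:P} with $\tO(\sqrt d\,LR/\vep)$ queries (Theorem~\ref{thm:cvx}).
It works in the oracle model of \citet{SZ23}, where only the second moment of the
stochastic gradient is bounded, and it has a gradient-free implementation. Together
with the lower bound, this determines the complexity with a gradient oracle for all $d$
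and all $\vep\le LR/100$, up to logarithmic factors (Theorem~\ref{thm:tight}).

QGTM$^+$ finds a $(\delta,\vep)$-Goldstein stationary point with
$\tO\big((1+\frac{\Delta}{\delta\vep})\frac{L\sqrt d}{\vep}\big)$ queries to either
oracle, where $\Delta$ is the initial gap (Theorem~\ref{thm:ncvx}). We do not claim that
this second bound is optimal.

\begin{table}[t]
\centering
\begin{tabular}{llll}
\toprule
Objective & Oracle & Reference & Quantum queries\\
\midrule
convex & gradient & \citet{SZ23} & $\tO(d^{5/8}\vep^{-3/2})$\\
convex & gradient & \citet{MOSZ25} & $\tO(d\vep^{-1})$\\
convex & gradient or value & Theorem~\ref{thm:cvx} & $\tO(d^{1/2}\vep^{-1})$\\
convex & gradient or value & \citep{SZ23}, Proposition~\ref{prop:lower}
 & $\Omega(\min\{d^{1/2}\vep^{-1},\vep^{-2}\})$\\
\midrule
non-convex & value & \citet{LGHL24} & $\tO(d^{3/2}\delta^{-1}\vep^{-7/3})$\\
non-convex & gradient or value & Theorem~\ref{thm:ncvx} & $\tO(d^{1/2}\delta^{-1}\vep^{-2})$\\
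\bottomrule
\end{tabular}
\caption{Query complexity with $L=R=\Delta=1$.}\label{tab:res}
\end{table}

Both methods estimate sums of gradients over dyadic blocks of time, with errors that
are Gaussian up to negligible total variation. Each error serves as the fresh random
value of a restarted tracker. The trackers then behave like momenta in contact with a
heat bath, and an entropy argument shows that all the errors together raise the
objective only slightly.

Several ingredients come from earlier work. Noise indexed by dyadic blocks is the tree
mechanism of \citet{DNPR10} and \citet{CSS11}, used for optimization in
\citep{KMSTTX21,KLT24}. Resampling momenta goes back to \citet{And80}. Related dynamics
appear in generalized Langevin methods~\citep{CKP20} and in Hamiltonian
descent~\citep{FW25}. Our sampler follows Jordan's gradient
algorithm~\citep{Jor05,GAW19} and the directional phases and dyadic shells of
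\citet{CHJ22}. It uses a Gaussian input state, as in Gaussian phase
estimation~\citep{CGW25}, and the Poisson acceptance rule of \citet{BPR06}. Certifying
Goldstein stationarity by averaging gradients along a short trajectory follows
\citet{CMO23}.

\section{Preliminaries}
\paragraph{Notations.}
We write $\|\cdot\|$ for the Euclidean norm, $\Pi_\X$ for the projection onto $\X$, and
$\|X\|_{L^2}=(\E\|X\|^2)^{1/2}$. For a random sequence $A^1,\dots,A^N$ we let
$\|A\|_*=(\frac1N\sum_t\E\|A^t\|^2)^{1/2}$. The notation $\tO$ hides factors
polylogarithmic in $d$ and in ratios of the problem parameters. Logarithms are natural.
Differential entropy is denoted by $\ent$. It is invariant under bijections that preserve
Lebesgue measure, and it is subadditive, with equality for independent blocks. For a
random vector $X\in\R^d$ and a fixed $x$,
\begin{equation}\label{eq:maxent}
\ent(X)\le\tfrac d2\log\big(2\pi e\,\E\|X-x\|^2/d\big),
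\end{equation}
with equality for isotropic Gaussians centered at $x$.

\paragraph{Oracles.}
A circuit \emph{prepares} a random variable if measuring a designated register of its
output gives that variable. We use either of the following two models.

\begin{assumption}[Gradient oracle \citep{SZ23}]\label{as:grad}
The function $f$ is $L$-Lipschitz. A unitary oracle, controlled on $x\in\R^d$, prepares a
random vector $\tilde g(x)$ with $\E\|\tilde g(x)\|^2\le L^2$ for all $x$ and
$\E\tilde g(x)=\nabla f(x)$ for almost all $x$.
\end{assumption}

For convex $f$, the last condition holds whenever $\E\tilde g(x)\in\partial f(x)$.

\begin{assumption}[Value oracle \citep{LGHL24}]\label{as:val}
We have $f(x)=\E_\xi F(x;\xi)$, where each $F(\cdot;\xi)$ is $L$-Lipschitz. One unitary
oracle prepares $\xi$, and another adds $F(x;\xi)$ to a register.
\end{assumption}

A query is a call to an oracle, to its inverse, or to a controlled version of either.
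As in these works, registers hold real numbers exactly and may be in continuous
superposition, and oracles are measurable in $x$. We count queries only.

\paragraph{Stationary condition.}
Let $\partial f$ be the Clarke subdifferential.
\begin{defn}
Let $\partial_\delta f(x)$ be the convex hull of $\bigcup_{\|y-x\|\le\delta}\partial f(y)$.
The point $x$ is $(\delta,\vep)$-Goldstein stationary if $\partial_\delta f(x)$ contains a
vector of norm at most $\vep$.
\end{defn}

\paragraph{Randomized smoothing.}
For $r>0$ let $f_r(x)=\E f(x+rw)$, where $w$ is uniform on the unit ball. This function is
convex when $f$ is.
\begin{prop}[\citet{LZJ22}]\label{prop:smooth}
If $f$ is $L$-Lipschitz, then $f_r$ is $L$-Lipschitz and $|f_r-f|\le Lr$. Its gradient
satisfies $\nabla f_r(x)=\E\nabla f(x+rw)\in\partial_rf(x)$ and is Lipschitz with constant
$L_r=cL\sqrt d/r$, for an absolute constant $c$.
\end{prop}

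\paragraph{Quantum subroutines.}
We use two standard results. Their circuits depend only on the numerical parameters, so
they can be applied with other registers acting as controls.
\begin{prop}[\citet{GSLW19}; see also \citet{LC19}]\label{prop:qsvt}
Let $U$ be a unitary and $\nu\in(0,1/2)$.
\begin{enumerate}
\item (Hamiltonian simulation.) Suppose $\langle0|U\ket0=A\in[-1,1]$. For $t>0$, a circuit
with $\mathcal O(t+\log(1/\nu))$ uses of controlled $U^{\pm1}$ maps $\ket0$ to a state within
distance $\nu$ of $e^{itA}\ket0$.
\item (Linear amplitude amplification.) Suppose $P$ is a known projector, $\gamma>1$ and
$\|PU\ket0\|\le1/(2\gamma)$. A circuit $U'$ with one extra qubit and
$\mathcal O(\gamma\log(\gamma/\nu))$ uses of $U^{\pm1}$ satisfies
$(\ket0\langle0|\otimes P)U'\ket0\ket0=(1+\nu')\gamma\,\ket0\,PU\ket0$. Here $|\nu'|\le\nu$, and
$\nu'$ is a fixed polynomial in $\|PU\ket0\|$.
\end{enumerate}
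\end{prop}

\section{QGTM}
This section treats convex $f$. The method touches the oracle only through the following
sampler. All proofs are in the appendix.

\begin{prop}[Gaussian gradient sums]\label{prop:sum}
Suppose Assumption~\ref{as:grad} or~\ref{as:val} holds, and fix $r>0$ and $\beta\in(0,L]$.
There is a measurable map $g_r:\R^d\to\R^d$ with $\|g_r(x)-\nabla f_r(x)\|\le\beta$ for all $x$
and the following property. Given points $x_1,\dots,x_m$, a scale $\sigma>0$ and
$\nu\in(0,1/2)$, one can sample from a law within total variation $\nu$ of
$\Nor(\sum_ig_r(x_i),\sigma^2\Id)$. The expected number of queries is at most
\[
\frac{mL}{\sigma}\cdot\operatorname{polylog}\Big(2+\frac{mL}\sigma+\frac L\beta+\frac1\nu\Big).
\]
\end{prop}

The cost has no additive constant. When $mL/\sigma$ is small, the sampler usually makes no
query. We can therefore take very short time steps at no extra cost.

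\paragraph{One cycle.}
Fix an integer $J\ge1$ and parameters $\eta,\vartheta,G>0$, and put
\[
N=2^J,\qquad\Lambda=J+1,\qquad a=\frac{\eta}{N^2},\qquad
\sigma^2=\frac{\vartheta}{ad},\qquad\chi=\frac{\eta G^2}{\vartheta}.
\]
For $j=0,\dots,J$, split $\{1,\dots,N\}$ into consecutive \emph{blocks} of length $2^j$, and let
$I_j(t)$ be the level-$j$ block that contains $t$. A block $I$ is a \emph{right} block if it
is the second half of a block one level up. In that case $I^-$ denotes the first half.
Given a vector field $g$ and iterates $y^t$, we write $g^t=g(y^t)$ and
$\Sigma_I=\sum_{t\in I}g^t$. Algorithm~\ref{alg:cycle} defines one cycle. Its line~5 is
implemented by Proposition~\ref{prop:sum} with scale $\sigma/(J-j)$. The lemmas below
assume exact sampling, and the theorems account for the sampling error.

\begin{algorithm}[ht]
\caption{$\textsc{Cycle}(x,g)$}\label{alg:cycle}
\begin{algorithmic}[1]
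\State Draw $y^0\sim\Nor\big(x,\frac{\vartheta^2}{G^2d}\Id\big)$
\For{$t=1,\dots,N$}
\For{each level $j$ such that $t$ is the first element of $I=I_j(t)$}
\If{$I$ is a right block}
\State Draw $V_I\sim\Nor((J-j)\Sigma_{I^-},\sigma^2\Id)$
\Else
\State Draw $V_I\sim\Nor(0,\sigma^2\Id)$
\EndIf
\EndFor
\State $y^t=y^{t-1}-a\sum_{j=0}^JV_{I_j(t)}$
\EndFor
\State \textbf{Return:} $y^0$, $y^N$ and $\bar y=\frac1N\sum_{t=1}^Ny^t$
\end{algorithmic}
\end{algorithm}

We first rewrite the update in terms of trackers. Let $Z_I$ be $V_I$ minus the mean with
which it was drawn. The $Z_I$ are independent $\Nor(0,\sigma^2\Id)$ vectors.

\begin{lem}[Tracking identity]\label{lem:track}
Let $q_j^t=Z_{I_j(t)}+\sum_{s\in I_j(t),\,s<t}g^s$ and $u^t=y^t-y^{t-1}$. Then
$u^t=-a\sum_{j=0}^Jq_j^t$.
\end{lem}

Thus tracker $j$ accumulates exact values of $g$ and restarts from Gaussian noise every
$2^j$ steps. The algorithm never learns the individual trackers, only their sum. We analyze
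the cycle for an objective $\Phi$ under the following condition.

\begin{assumption}\label{as:cycle}
The function $\Phi$ is $G$-Lipschitz, $g$ is measurable with $\|g\|\le G$, and for all $y,y'$,
\begin{equation}\label{eq:model}
\Phi(y)-\Phi(y')\le\ip{g(y)}{y-y'}+\beta\|y-y'\|+\tfrac H2\|y-y'\|^2 .
\end{equation}
The parameters satisfy $1\le\chi\le N$, $\beta\le G/(2\chi)$ and $2H\eta\Lambda\chi\le N$.
\end{assumption}

For a fixed starting point $x$, define
\[
\kappa_I=\frac a\vartheta\,\E\|Z_I+\Sigma_I\|^2,\qquad
W=\Lambda\vartheta+\frac\vartheta2\sum_I\big(\kappa_I-1-\log\kappa_I\big),
\]
where the sum runs over the blocks of all levels. Each summand is non-negative.

\begin{lem}[Descent property]\label{lem:descent}
Under Assumption~\ref{as:cycle}, $\E\Phi(y^N)\le\Phi(x)-W+6\Lambda\vartheta$.
\end{lem}

Lemma~\ref{lem:descent} is the main step. A cycle has $2N-1$ noise vectors, and a direct
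energy bound would charge $\vartheta/2$ for each of them. The entropy term reduces the total
charge to $\mathcal O(\vartheta\log N)$. The next lemma shows that the decrease $W$ controls the
whole trajectory.

\begin{lem}[Trajectory bounds]\label{lem:traj}
Let $S^t=\sum_{s=t}^Ng^s$ and $\bar g=S^1/N$. Under Assumption~\ref{as:cycle},
\[
\|\bar g\|_{L^2}\le\sqrt{8W/\eta},\qquad
\|S\|_*\le\sqrt{8\Lambda W/a},\qquad
\|u\|_*\le\Lambda\sqrt{8\Lambda aW}.
\]
\end{lem}

For convex objectives these bounds give a certificate of near-optimality.

\begin{lem}\label{lem:gap}
Let $\Phi$ be convex and let Assumption~\ref{as:cycle} hold with $H=0$. If $\|x-x^*\|\le R$ and
$\vartheta\le GR$, then $\E\Phi(\bar y)-\Phi(x^*)\le3R^2/\eta+11\Lambda^2W$.
\end{lem}

If $W$ is large, then $y^N$ improves on $x$. If $W$ is small, then $\bar y$ is nearly optimal.
QGTM uses a fixed mixture of the two points, so it does not need to know $W$. It handles
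the constraint with an exact penalty:
\begin{equation}\label{eq:penalty}
\Phi(y)=f_r(y)+L\operatorname{dist}(y,\X),\qquad
g(y)=g_r(y)+L\,\frac{y-\Pi_\X y}{\|y-\Pi_\X y\|},
\end{equation}
where the last term is zero on $\X$. Block sums of this term are computed without queries.

\begin{algorithm}[ht]
\caption{QGTM}\label{alg:qgtm}
\begin{algorithmic}[1]
\Require $x_0\in\X$, $K$, $\lambda=1/(12\Lambda^2)$, and $g$ from \eqref{eq:penalty}
\For{$k=0,\dots,K-1$}
\State $(y^0,y^N,\bar y)=\textsc{Cycle}(x_k,g)$
\State $x_{k+1}=\Pi_\X\big((1-\lambda)y^N+\lambda\bar y\big)$
\EndFor
\State \textbf{Return:} $x_K$
\end{algorithmic}
\end{algorithm}

\begin{thm}\label{thm:cvx}
Let $f$ be convex, let Assumption~\ref{as:grad} or~\ref{as:val} hold, and let $0<\vep\le LR$. Set
\[
G=3L,\quad r=\frac{\vep}{16L},\quad\eta=\frac{24R^2}\vep,\quad
\vartheta=\frac{\vep}{576\Lambda^3},\quad\beta=\frac L\chi,\quad
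K=\Big\lceil12\Lambda^2\log\frac{8LR}\vep\Big\rceil,
\]
with $J$ the least positive integer for which $N\ge\chi$. Then QGTM returns $x_K\in\X$ with
$\E f(x_K)-\min_\X f\le\vep$, and its expected number of queries is $\tO(\sqrt d\,LR/\vep)$.
Moreover, an $\vep$-optimal point can be found with probability at least $2/3$ using
$\tO(\sqrt d\,LR/\vep)$ queries in the worst case.
\end{thm}

\begin{rem}
Taking $\X$ to be a ball covers the unconstrained formulation of \citet{SZ23}, in which a
bound on the norm of a minimizer is given.
\end{rem}

\section{QGTM$^+$}
We now drop convexity and take $\X=\R^d$. Lemmas~\ref{lem:descent} and~\ref{lem:traj} apply
to $\Phi=f_r$ with $H=L_r$. The smoothness constant affects only the number of time steps, so
it enters the query complexity only through logarithms. A cycle with small $W$ has a short
trajectory and a small average gradient, which certifies Goldstein stationarity.

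\begin{algorithm}[ht]
\caption{QGTM$^+$}\label{alg:plus}
\begin{algorithmic}[1]
\Require $x_0\in\R^d$, $K$
\For{$k=0,\dots,K-1$}
\State $(y^0,y^N,\bar y)=\textsc{Cycle}(x_k,g_r)$
\State $z_k=y^0$ and $x_{k+1}=y^N$
\EndFor
\State \textbf{Return:} $z_k$ for a uniformly random $k\in\{0,\dots,K-1\}$
\end{algorithmic}
\end{algorithm}

\begin{thm}\label{thm:ncvx}
Let Assumption~\ref{as:grad} or~\ref{as:val} hold, let $f(x_0)-\inf f\le\Delta$ with $\Delta>0$,
and let $\delta>0$ and $0<\vep\le L$. Set
\[
G=3L,\quad r=\min\Big\{\frac\delta2,\frac\Delta L\Big\},\quad
\eta=\frac{\delta}{\vep\Lambda^{3/2}},\quad
\vartheta=\frac{\delta\vep}{160^2\Lambda^{5/2}},\quad\beta=\frac L\chi,\quad
K=\Big\lceil\frac{\Delta}{\Lambda\vartheta}\Big\rceil,
\]
with $J$ the least positive integer for which $N\ge\chi\max\{1,2L_r\eta\Lambda\}$. Then QGTM$^+$,
stopped after
\[
\tO\Big(\Big(1+\frac{\Delta}{\delta\vep}\Big)\frac{L\sqrt d}{\vep}\Big)
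\]
queries, returns a $(\delta,\vep)$-Goldstein stationary point of $f$ with probability at least
$2/3$.
\end{thm}

\section{Optimality}
The following lower bound is due to \citet{SZ23} for the gradient oracle in the range
$\vep\lesssim LR/\sqrt d$. We include a short proof, by the adversary method~\citep{Amb02}, that
covers both oracles and every dimension.

\begin{prop}\label{prop:lower}
Let $\X$ be a ball of diameter $R$ and let $\vep\le LR/100$. Suppose a quantum algorithm finds
an $\vep$-optimal point with probability at least $2/3$ for every linear $f$, under
Assumption~\ref{as:grad} or under Assumption~\ref{as:val}. Then it makes
$\Omega(\min\{\sqrt d\,LR/\vep,(LR/\vep)^2\})$ queries in the worst case.
\end{prop}

Measuring the gradient oracle and running projected stochastic gradient descent takes
$\mathcal O((LR/\vep)^2)$ queries. Combining this with Theorem~\ref{thm:cvx} and
Proposition~\ref{prop:lower} gives the full answer.

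\begin{thm}\label{thm:tight}
For every $d\ge1$ and $\vep\le LR/100$, the bounded-error quantum query complexity of the
convex problem \eqref{eq:P} under Assumption~\ref{as:grad} is
\[
\tilde\Theta\Big(\min\Big\{\frac{\sqrt d\,LR}{\vep},\ \frac{L^2R^2}{\vep^2}\Big\}\Big).
\]
The same holds under Assumption~\ref{as:val} when $d\le(LR/\vep)^2$.
\end{thm}

\section{Conclusion}
Up to logarithmic factors, stochastic non-smooth convex optimization has the same quantum
query complexity as mean estimation. A polynomial speedup over stochastic gradient descent
exists exactly when $d$ is polynomially smaller than $(LR/\vep)^2$. The same cycle improves
the quantum complexity of finding Goldstein stationary points. We have not optimized the
logarithmic factors or analyzed gate complexity. It also remains open whether
$\sqrt d\,\delta^{-1}\vep^{-2}$ is optimal for non-convex problems in moderate dimension.

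\begin{thebibliography}{99}\small
\bibitem[Ambainis(2002)]{Amb02} A.~Ambainis. Quantum lower bounds by quantum arguments. \emph{J. Comput. Syst. Sci.}, 2002.
\bibitem[Andersen(1980)]{And80} H.~C. Andersen. Molecular dynamics simulations at constant pressure and/or temperature. \emph{J. Chem. Phys.}, 1980.
\bibitem[Beskos et~al.(2006)]{BPR06} A.~Beskos, O.~Papaspiliopoulos, and G.~O. Roberts. Retrospective exact simulation of diffusion sample paths with applications. \emph{Bernoulli}, 2006.
\bibitem[Chak et~al.(2020)]{CKP20} M.~Chak, N.~Kantas, and G.~A. Pavliotis. On the generalised Langevin equation for simulated annealing. arXiv:2003.06448, 2020.
\bibitem[Chan et~al.(2011)]{CSS11} T.-H.~H. Chan, E.~Shi, and D.~Song. Private and continual release of statistics. \emph{ACM Trans. Inf. Syst. Secur.}, 2011.
\bibitem[Chen et~al.(2025)]{CGW25} Y.~Chen, A.~Gily\'en, and R.~de~Wolf. A quantum speed-up for approximating the top eigenvectors of a matrix. In \emph{SODA}, 2025.
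\bibitem[Cornelissen et~al.(2022)]{CHJ22} A.~Cornelissen, Y.~Hamoudi, and S.~Jerbi. Near-optimal quantum algorithms for multivariate mean estimation. In \emph{STOC}, 2022.
\bibitem[Cutkosky et~al.(2023)]{CMO23} A.~Cutkosky, H.~Mehta, and F.~Orabona. Optimal stochastic non-smooth non-convex optimization through online-to-non-convex conversion. In \emph{ICML}, 2023.
\bibitem[Dwork et~al.(2010)]{DNPR10} C.~Dwork, M.~Naor, T.~Pitassi, and G.~N. Rothblum. Differential privacy under continual observation. In \emph{STOC}, 2010.
\bibitem[Fu and Wibisono(2025)]{FW25} Q.~Fu and A.~Wibisono. Hamiltonian descent algorithms for optimization: Accelerated rates via randomized integration time. arXiv preprint, 2025.
\bibitem[Garg et~al.(2021)]{GKNS21} A.~Garg, R.~Kothari, P.~Netrapalli, and S.~Sherif. No quantum speedup over gradient descent for non-smooth convex optimization. In \emph{ITCS}, 2021.
\bibitem[Gily\'en et~al.(2019a)]{GAW19} A.~Gily\'en, S.~Arunachalam, and N.~Wiebe. Optimizing quantum optimization algorithms via faster quantum gradient computation. In \emph{SODA}, 2019.
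\bibitem[Gily\'en et~al.(2019b)]{GSLW19} A.~Gily\'en, Y.~Su, G.~H. Low, and N.~Wiebe. Quantum singular value transformation and beyond: Exponential improvements for quantum matrix arithmetics. In \emph{STOC}, 2019.
\bibitem[Jordan(2005)]{Jor05} S.~P. Jordan. Fast quantum algorithm for numerical gradient estimation. \emph{Phys. Rev. Lett.}, 2005.
\bibitem[Kairouz et~al.(2021)]{KMSTTX21} P.~Kairouz, B.~McMahan, S.~Song, O.~Thakkar, A.~Thakurta, and Z.~Xu. Practical and private (deep) learning without sampling or shuffling. In \emph{ICML}, 2021.
\bibitem[Kornowski(2026)]{Kor26} G.~Kornowski. The complexity of finding stationary points in nonsmooth nonconvex optimization. arXiv:2609.17780, 2026.
\bibitem[Kornowski et~al.(2024)]{KLT24} G.~Kornowski, D.~Liu, and K.~Talwar. Improved sample complexity for private nonsmooth nonconvex optimization. arXiv:2410.05880, 2024.
\bibitem[Kornowski and Shamir(2024)]{KS24} G.~Kornowski and O.~Shamir. An algorithm with optimal dimension-dependence for zero-order nonsmooth nonconvex stochastic optimization. \emph{JMLR}, 2024.
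\bibitem[Lin et~al.(2022)]{LZJ22} T.~Lin, Z.~Zheng, and M.~I. Jordan. Gradient-free methods for deterministic and stochastic nonsmooth nonconvex optimization. In \emph{NeurIPS}, 2022.
\bibitem[Lin et~al.(2023)]{LXDL23} Z.~Lin, J.~Xia, Q.~Deng, and L.~Luo. Decentralized gradient-free methods for stochastic non-smooth non-convex optimization. arXiv:2310.11973, 2023.
\bibitem[Liu et~al.(2024)]{LGHL24} C.~Liu, C.~Guan, J.~He, and J.~C.~S. Lui. Quantum algorithms for non-smooth non-convex optimization. In \emph{NeurIPS}, 2024.
\bibitem[Low and Chuang(2019)]{LC19} G.~H. Low and I.~L. Chuang. Hamiltonian simulation by qubitization. \emph{Quantum}, 2019.
\bibitem[Marsden et~al.(2025)]{MOSZ25} A.~Marsden, L.~O'Carroll, A.~Sidford, and C.~Zhang. Isotropic noise in stochastic and quantum convex optimization. In \emph{NeurIPS}, 2025.
\bibitem[Menart and Nikolov(2025)]{MN25} M.~Menart and A.~Nikolov. On the gradient complexity of private optimization with private oracles. arXiv:2511.13999, 2025.
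\bibitem[Nemirovski and Yudin(1983)]{NY83} A.~Nemirovski and D.~Yudin. \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.
\bibitem[Sidford and Zhang(2023)]{SZ23} A.~Sidford and C.~Zhang. Quantum speedups for stochastic optimization. In \emph{NeurIPS}, 2023.
\bibitem[Zhang et~al.(2020)]{ZLJSJ20} J.~Zhang, H.~Lin, S.~Jegelka, S.~Sra, and A.~Jadbabaie. Complexity of finding stationary points of nonconvex nonsmooth functions. In \emph{ICML}, 2020.
\end{thebibliography}

\appendix
\section*{Appendix}
Appendix~\ref{app:sum} constructs the sampler. Appendices~\ref{app:cvx} and~\ref{app:ncvx}
analyze the two methods, and Appendix~\ref{app:lower} proves the lower bound.

\section{Gaussian Gradient Sums}\label{app:sum}
\subsection{An auxiliary lemma}
The following notion lets us treat both oracles together.

\begin{defn}
A $B$-\emph{probe} of cost $Q$ for a map $g:\R^d\to\R^d$ is a family of circuits indexed by
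$\zeta>0$, each making at most $Q$ queries. Controlled on $x,v\in\R^d$, the circuit prepares a
real random variable $Y(x,v;\omega)$, where the law of $\omega$ does not depend on $v$. For every
$\omega$ the map $v\mapsto Y(x,v;\omega)$ is odd and $B$-Lipschitz, and
\[
|\E_\omega Y(x,v;\omega)-\ip{g(x)}v|\le\zeta B\|v\|^2 .
\]
\end{defn}

Letting $v\to0$ shows that $\|g(x)\|\le B$.

\begin{lem}\label{lem:probe}
Suppose $g$ has a $B$-probe of cost $Q$. Given $x_1,\dots,x_m$, $\sigma>0$ and $\nu\in(0,1/2)$, let
$\theta=mB/\sigma$. One can sample within total variation $\nu$ of
$\Nor(\sum_ig(x_i),\sigma^2\Id)$ with $\mathcal O\big(Q\theta\log^{3/2}((2+\theta)/\nu)\big)$ queries in
expectation.
\end{lem}

\begin{proof}
Let $\mu=\frac1{mB}\sum_ig(x_i)$, so that $\|\mu\|\le1$, and let $\ell(v)=\ip\mu v$. It suffices to
sample from $\Nor(\theta\mu,\Id)$ and multiply by $\sigma$. Set
\[
C=2\sqrt{\log\frac{48(1+\theta)}\nu}\ge1,\qquad\zeta=\frac{\nu}{48d(1+\theta)} .
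\]
One use of the probe, with a uniformly random index $i$ in superposition, prepares
$Y(v)=Y(x_i,v;\omega)/B$. Let $Y_C(v)$ be this variable clipped to $[-C,C]$, and let
$\bar Y(v)=\E_{i,\omega}Y_C(v)$.

Take $v\sim\Nor(0,\Id)$. For fixed $(i,\omega)$, the function $Y$ is $1$-Lipschitz in $v$ and has
mean zero, since it is odd. Gaussian concentration gives $\Pr(|Y|>s)\le2e^{-s^2/2}$. Hence
\[
\E(|Y|-C)_+^2\le\int_0^\infty4s\,e^{-(C+s)^2/2}\,ds\le4e^{-C^2/2}.
\]
Using Jensen's inequality and $(\E\|v\|^4)^{1/2}\le2d$, we obtain
\begin{equation}\label{eq:clip}
\|\bar Y-\ell\|_{L^2}\le2e^{-C^2/4}+2\zeta d=\frac{\nu}{12(1+\theta)} .
\end{equation}

\textbf{Case $\theta C>1$.} Let $U_v$ prepare $Y_C(v)$. Let $T$ rotate one extra qubit so that its
top-left matrix entry is $Y_C/C$. Then $\langle0|U_v^\dagger TU_v\ket0=\bar Y(v)/C$. Prepare a register
in the state $\Psi(v)=(2\pi)^{-d/4}e^{-\|v\|^2/4}$, for which $|\Psi|^2$ is the standard Gaussian
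density. Apply Proposition~\ref{prop:qsvt}(1), controlled on $v$, with $t=\theta C/2$ and error
$\nu/2$. This produces $e^{i\theta\bar Y/2}\Psi$ up to error $\nu/2$, with
$\mathcal O(\theta C+\log(1/\nu))$ uses of the probe. Since $\theta C>1$, this is
$\mathcal O(\theta C\log(1/\nu))$.

By \eqref{eq:clip}, the state is within $\nu/2+\frac\theta2\|\bar Y-\ell\|_{L^2}\le\nu$ of
$e^{i\theta\ell/2}\Psi$. The Fourier transform of the latter state has squared modulus proportional
to $e^{-2\|k-\theta\mu/2\|^2}$. We apply the Fourier transform, measure $k$, and return $2k$. For
the ideal state the output law is $\Nor(\theta\mu,\Id)$. The total variation error is at most the
distance between the two states.

\textbf{Case $\theta C\le1$.} Repeat the following trial until it accepts. Draw $v\sim\Nor(0,\Id)$
and $n\sim\mathrm{Poisson}(2\theta C)$. Obtain $n$ independent copies $Y_1,\dots,Y_n$ of $Y_C(v)$ by
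measurement, and accept $v$ with probability $\prod_{k=1}^n\frac{C+Y_k}{2C}$. Given $v$, the
acceptance probability is
\[
\exp\Big(2\theta C\Big(\frac{C+\bar Y(v)}{2C}-1\Big)\Big)=e^{\theta\bar Y(v)-\theta C}\ge e^{-2}.
\]
By Wald's identity, the expected number of probe uses is at most $2e^2\theta C$.

Relative to $\Nor(0,\Id)$, the output has density proportional to $e^{\theta\bar Y}$, and the target
has density proportional to $e^{\theta\ell}$. Since $\E e^{\theta\ell}\ge1$, their total variation
distance is at most
\[
\E|e^{\theta\bar Y}-e^{\theta\ell}|
\le\theta\|\bar Y-\ell\|_{L^2}\big(\|e^{\theta\bar Y}\|_{L^2}+\|e^{\theta\ell}\|_{L^2}\big)
\le2e\,\theta\|\bar Y-\ell\|_{L^2}\le\nu .
\]
Here we used $\theta\bar Y\le1$, $\|e^{\theta\ell}\|_{L^2}=e^{\theta^2\|\mu\|^2}\le e$, and \eqref{eq:clip}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sum}}
\textbf{Value oracle.} Take $g_r=\nabla f_r$. Prepare $\omega=(w,\xi)$ with $w$ uniform on the unit
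ball, and compute the two-point difference
\[
Y(x,v;\omega)=\frac{F(x+rw+\tau v;\xi)-F(x+rw-\tau v;\xi)}{2\tau}.
\]
It is odd and $L$-Lipschitz in $v$. Its mean is $(f_r(x+\tau v)-f_r(x-\tau v))/(2\tau)$, which is
within $L_r\tau\|v\|^2/2$ of $\ip{\nabla f_r(x)}v$. With $\tau=2\zeta L/L_r$ this is an $L$-probe of
constant cost, and Lemma~\ref{lem:probe} applies.

\textbf{Gradient oracle.} One query at $x+rw$, with $w$ in superposition, prepares a vector $X$
with $\E X=\nabla f_r(x)$ and $\E\|X\|^2\le L^2$. Let $k_0=\lceil\log_2(L/\beta)\rceil$ and define the events
\[
A_0=\{\|X\|\le4L\},\qquad A_k=\{2^{k+1}L<\|X\|\le2^{k+2}L\}\quad(1\le k\le k_0).
\]
Put $X_0=X\mathbf 1_{A_0}$. For $k\ge1$, Markov's inequality gives $\Pr(A_k)^{1/2}\le2^{-k-1}$ for
every $x$. Apply Proposition~\ref{prop:qsvt}(2) to the projector onto $A_k$, with $\gamma=2^k$ and
error $\nu_0=\beta/(6L)$. Let $X_k$ be $4^{-k}X$ when the extra qubit is $0$ and $A_k$ holds, and zero
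otherwise. Then for all $0\le k\le k_0$,
\[
\|X_k\|\le2^{2-k}L,\qquad g^{(k)}(x):=\E X_k=(1+\nu_k(x))^2\,\E[X\mathbf 1_{A_k}],\qquad|\nu_k(x)|\le\nu_0 .
\]
Preparing $X_k$ takes $\mathcal O(2^k\log(2^k/\nu_0))$ queries. The map $g_r=\sum_kg^{(k)}$ is
measurable, and
\[
\|g_r(x)-\nabla f_r(x)\|\le3\nu_0\E\|X\|+\E\big[\|X\|\mathbf 1\{\|X\|>2^{k_0+2}L\}\big]
\le\frac\beta2+\frac\beta4 .
\]
The variable $\ip{X_k}v$ is a $2^{2-k}L$-probe for $g^{(k)}$. Apply Lemma~\ref{lem:probe} to each
$g^{(k)}$ independently, with scale $\sigma/\sqrt{k_0+1}$ and tolerance $\nu/(k_0+1)$, and add the
results. The sum is within $\nu$ of the required law. In the cost of the $k$-th term, the factor
$2^k$ in $Q$ cancels the factor $2^{-k}$ in $\theta$. Each term therefore costs $mL/\sigma$ times
polylogarithmic factors.\qed

\section{Convergence Analysis for QGTM}\label{app:cvx}
\subsection{Proof of Lemma~\ref{lem:track}}
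The set $\{s\in I_j(t):s<t\}$ is the disjoint union of the blocks $I_i(t)^-$ over the levels $i<j$
at which $I_i(t)$ is a right block. Let $E_i^t=\Sigma_{I_i(t)^-}$ if $I_i(t)$ is a right block, and
let $E_i^t=0$ otherwise. Then $q_j^t=Z_{I_j(t)}+\sum_{i<j}E_i^t$. Summing over $j$ gives
\begin{equation}\label{eq:vel}
\sum_{j=0}^Jq_j^t=\sum_{i=0}^J\big(Z_{I_i(t)}+(J-i)E_i^t\big)=\sum_{i=0}^JV_{I_i(t)}=-\frac{u^t}a ,
\end{equation}
which is the claim.\qed

\subsection{Proof of Lemma~\ref{lem:descent}}
We start with a crude bound on the steps. We have $\|q_j^t\|_{L^2}\le\sqrt{\vartheta/a}+NG$, and
$\chi\ge1$ gives $\sqrt{\eta\vartheta}\le\eta G$. Lemma~\ref{lem:track} then yields
\begin{equation}\label{eq:crude}
\|u^t\|_{L^2}\le\frac{\ell_0}N,\qquad\text{where }\ell_0=2\Lambda\eta G .
\end{equation}

Consider the state $X=(y,p_0,\dots,p_J)$, started at $y=y^0$ and $p_j=Z_{I_j(1)}$. By
Lemma~\ref{lem:track}, step $t$ of the cycle consists of three operations.
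\begin{enumerate}
\item[(i)] Replace $y$ by $y-a\sum_jp_j$.
\item[(ii)] Add $g(y)$ to every $p_j$.
\item[(iii)] For each $j$ such that $t$ is the last element of $I_j(t)$, replace $p_j$ by a fresh
$\Nor(0,\sigma^2\Id)$ vector.
\end{enumerate}
We perform (iii) one level at a time, and we also perform it at $t=N$. At the start of step $t$
we have $p_j=q_j^t$. Define the Lyapunov function
\[
\mathcal L(X)=\E\Big[\Phi(y)+\frac a2\sum_{j=0}^J\|p_j\|^2\Big]-\frac\vartheta d\,\ent(X).
\]
All second moments are finite, so every entropy below is less than $+\infty$. The initial state is
a non-degenerate Gaussian. The inequalities below show by induction that $X$ keeps a density and
that $\ent(X)>-\infty$.

\textbf{Operations (i) and (ii).} Each is a measurable shear. By Fubini's theorem it is a
bijection that preserves Lebesgue measure, so $\ent(X)$ does not change. The expression in
brackets changes by
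\[
\Phi(y^t)-\Phi(y^{t-1})+a\Big\langle g^t,\sum_jq_j^t\Big\rangle+\frac{a\Lambda}2\|g^t\|^2
\le\beta\|u^t\|+\frac H2\|u^t\|^2+\frac{a\Lambda G^2}2,
\]
where we used $a\sum_jq_j^t=-u^t$ and \eqref{eq:model}. By \eqref{eq:crude} and
Assumption~\ref{as:cycle}, the total increase of $\mathcal L$ over the $N$ steps is at most
\begin{equation}\label{eq:work}
\beta\ell_0+\frac{H\ell_0^2}{2N}+\frac{\Lambda\eta G^2}{2N}
\le\Lambda\vartheta+\Lambda\vartheta+\frac{\Lambda\vartheta}2 .
\end{equation}

\textbf{Operation (iii).} At the end of a level-$j$ block $I$ we have $p_j=Z_I+\Sigma_I$, so
$\E\|p_j\|^2=\kappa_I\sigma^2d$. The restart changes the expectation in $\mathcal L$ by
$\frac\vartheta2(1-\kappa_I)$. Let $X'$ denote the state with $p_j$ omitted. By subadditivity and
\eqref{eq:maxent}, the entropy before the restart is at most
$\ent(X')+\frac d2\log(2\pi e\kappa_I\sigma^2)$. After the restart it equals
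$\ent(X')+\frac d2\log(2\pi e\sigma^2)$. Hence $\mathcal L$ decreases by at least
$\frac\vartheta2(\kappa_I-1-\log\kappa_I)$. Summed over all blocks, these decreases amount to
$W-\Lambda\vartheta$.

\textbf{Endpoints.} In both the initial and the final state, the $p_j$ are independent
$\Nor(0,\sigma^2\Id)$ vectors that are independent of $y$. Their contributions to $\mathcal L$ cancel,
and we obtain
\begin{equation}\label{eq:ends}
\E\Phi(y^N)\le\E\Phi(y^0)+\frac\vartheta d\big(\ent(y^N)-\ent(y^0)\big)-W+\frac72\Lambda\vartheta .
\end{equation}
Since $\|y^0-x\|_{L^2}=\vartheta/G$, we have $\E\Phi(y^0)\le\Phi(x)+\vartheta$. By \eqref{eq:crude},
$\|y^N-x\|_{L^2}\le\vartheta/G+\ell_0$. Therefore \eqref{eq:maxent} gives
\[
\frac1d\big(\ent(y^N)-\ent(y^0)\big)\le\log\Big(1+\frac{G\ell_0}\vartheta\Big)
=\log(1+2\Lambda\chi)\le\log(1+\Lambda2^\Lambda)\le\Lambda\log4 .
\]
Substituting into \eqref{eq:ends} and using $1+\log4+7/2<6$ proves the lemma.\qed

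\subsection{Proof of Lemma~\ref{lem:traj}}
Let $\rho_j^2$ be the average of $\E\|\Sigma_I\|^2$ over the blocks of level $j$. The inequality
$\log\kappa\le\log2+\kappa/2-1$ gives $\kappa+1\le2(\kappa-1-\log\kappa)+3$. Hence
\[
\E\|\Sigma_I\|^2\le2\E\|Z_I+\Sigma_I\|^2+2\E\|Z_I\|^2=\frac{2\vartheta}a(\kappa_I+1)
\le\frac{2\vartheta}a\big(2(\kappa_I-1-\log\kappa_I)+3\big).
\]
We average within each level, bound the average of the non-negative terms
$\kappa_I-1-\log\kappa_I$ by their sum, and add over levels. This gives
\[
\sum_{j=0}^J\rho_j^2\le\frac{8(W-\Lambda\vartheta)+6\Lambda\vartheta}a\le\frac{8W}a,
\qquad\text{so}\qquad\sum_{j=0}^J\rho_j\le\sqrt{\frac{8\Lambda W}a}.
\]
The first claim follows from $\|\bar g\|_{L^2}=\rho_J/N$ and $aN^2=\eta$.

Each block of level $i$ appears in $E_i^t$ for at most $2^i$ values of $t$, so $\|E_i\|_*\le\rho_i$.
Since $S^t=S^1-\sum_{i<J}E_i^t$, we get $\|S\|_*\le\sum_j\rho_j$, which is the second claim.
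Finally, \eqref{eq:vel} and $\Lambda\vartheta\le W$ give
\[
\|u\|_*\le a\Big(\Lambda\sqrt{\vartheta/a}+J\sum_i\rho_i\Big)
\le\sqrt{\Lambda aW}+J\sqrt{8\Lambda aW}\le\Lambda\sqrt{8\Lambda aW},
\]
which is the third.\qed

\subsection{Proof of Lemma~\ref{lem:gap}}
Apply \eqref{eq:model} with $y=y^t$ and $y'=x^*$, average over $t$, and write
$y^t=y^0+\sum_{s\le t}u^s$. By convexity,
\[
\Phi(\bar y)-\Phi(x^*)\le\ip{\bar g}{y^0-x^*}+\frac1N\sum_{t=1}^N\ip{S^t}{u^t}
+\frac\beta N\sum_{t=1}^N\|y^t-x^*\| .
\]
We bound the three expectations separately. Since $\vartheta/G\le R$, we have
$\|y^0-x^*\|_{L^2}\le\sqrt2R$. By Lemma~\ref{lem:traj}, the first expectation is at most
$4R\sqrt{W/\eta}\le2W+2R^2/\eta$, and the second is at most $\|S\|_*\|u\|_*\le8\Lambda^2W$. By
\eqref{eq:crude}, the third is at most $\beta(\sqrt2R+\ell_0)$. Here
$\beta\le\vartheta/(2\eta G)\le R/(2\eta)$ and $\beta\ell_0\le\Lambda\vartheta\le W$, so the third is at most
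$R^2/\eta+W$. Adding the three bounds proves the lemma.\qed

\subsection{Proof of Theorem~\ref{thm:cvx}}
\textbf{Parameters.} We have $\chi=124416\,\Lambda^3(LR/\vep)^2\ge1$, so $J$ exists and
$\Lambda=\mathcal O(\log(2LR/\vep))$. The function $\Phi$ in \eqref{eq:penalty} is convex and
$2L$-Lipschitz. At every point, $g$ is within $\beta\le L$ of a subgradient of $\Phi$. Hence
Assumption~\ref{as:cycle} holds with $G=3L$ and $H=0$, and also $\vartheta\le GR$. Because $f_r$ is
$L$-Lipschitz, $\Phi(\Pi_\X y)\le\Phi(y)$ for all $y$. Thus a minimizer $x^*$ of $f_r$ over $\X$
minimizes $\Phi$ over $\R^d$.

\textbf{Accuracy.} Suppose first that sampling is exact, and let $e_k=\Phi(x_k)-\Phi(x^*)$.
Condition on $x_k$. Convexity and Lemmas~\ref{lem:descent} and~\ref{lem:gap} give
\[
\E[e_{k+1}\mid x_k]\le(1-\lambda)(e_k-W+6\Lambda\vartheta)
+\lambda\Big(\frac{3R^2}\eta+11\Lambda^2W\Big).
\]
The coefficient of $W$ is non-positive, since $11\Lambda^2\lambda=11/12\le1-\lambda$. Unrolling the
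recursion from $e_0\le LR$ yields
\[
\E e_K\le e^{-\lambda K}LR+72\Lambda^3\vartheta+\frac{3R^2}\eta\le\frac{3\vep}8 .
\]
Therefore $\E f(x_K)-\min_\X f\le3\vep/8+2Lr=\vep/2$.

The method calls the sampler fewer than $KN$ times. We run each call with tolerance
$\vep/(2LRKN)$. Coupling the calls one at a time shows that the output is within total variation
$\vep/(2LR)$ of the ideal output. Since $f$ varies by at most $LR$ on $\X$, the expected error is at
most $\vep$.

\textbf{Queries.} Level $j<J$ has $N/2^{j+1}$ right blocks. Each needs a sum over $2^j$ points at
scale $\sigma/(J-j)$. By Proposition~\ref{prop:sum}, the expected cost of one cycle is
\begin{equation}\label{eq:cost}
\sum_{j<J}\frac N{2^{j+1}}\cdot\tO\Big(\frac{2^j(J-j)L}\sigma\Big)
=\tO\Big(\frac{NL}\sigma\Big)=\tO\Big(L\sqrt{\frac{\eta d}\vartheta}\Big).
\end{equation}
This is $\tO(\sqrt d\,LR/\vep)$, and $K$ is polylogarithmic.

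For the last assertion, run the method with accuracy $\vep/6$ and stop it once it reaches six times
the bound on its expected cost. By Markov's inequality, each of the two ways to fail has
probability at most $1/6$.\qed

\section{Convergence Analysis for QGTM$^+$}\label{app:ncvx}
\subsection{Proof of Theorem~\ref{thm:ncvx}}
We have $\chi=9\cdot160^2\Lambda(L/\vep)^2\ge1$, and so $\beta\le\vep/2$. The condition that defines $J$
compares $2^J$ with a quantity polynomial in $J$, $d$, $L/\vep$ and $\delta/r$. Hence $J$ exists and is
logarithmic in these parameters. By Proposition~\ref{prop:smooth}, Assumption~\ref{as:cycle} holds
for $\Phi=f_r$, $g=g_r$ and $H=L_r$. Moreover, $\Phi(x_0)-\inf\Phi\le\Delta+Lr\le2\Delta$.

Suppose first that sampling is exact. Let $W_k$ be the value of $W$ for the cycle started at $x_k$.
Summing Lemma~\ref{lem:descent} over the cycles gives
\[
\frac1K\sum_{k=0}^{K-1}\E W_k\le\frac{2\Delta}K+6\Lambda\vartheta\le8\Lambda\vartheta .
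\]
For a uniformly random cycle, Lemma~\ref{lem:traj} and Jensen's inequality yield
\[
\E\|\bar g\|\le8\sqrt{\frac{\Lambda\vartheta}\eta}=\frac\vep{20},\qquad
\E\sum_{t=1}^N\|u^t\|\le8\Lambda^2\sqrt{\eta\vartheta}=\frac\delta{20}.
\]
By Markov's inequality, with probability at least $4/5$ we have both $\|\bar g\|\le\vep/2$ and
$\|y^t-y^0\|\le\delta/2$ for all $t$. On this event,
$\nabla f_r(y^t)\in\partial_rf(y^t)\subseteq\partial_\delta f(y^0)$ for all $t$. The average of these
gradients lies in $\partial_\delta f(y^0)$ and has norm at most $\|\bar g\|+\beta\le\vep$. So the output is
$(\delta,\vep)$-Goldstein stationary.

We run each call to the sampler with tolerance $1/(30KN)$, which lowers the success probability by
at most $1/30$. By \eqref{eq:cost}, each cycle costs $\tO(L\sqrt d/\vep)$ queries in expectation, and
$K=\tO(1+\Delta/(\delta\vep))$. Stopping at ten times the bound on the expected cost lowers the
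success probability by at most $1/10$. What remains is at least $4/5-1/30-1/10=2/3$.\qed

\section{Lower Bound}\label{app:lower}
\subsection{Proof of Proposition~\ref{prop:lower}}
Rescale so that $L=1$ and $\X$ is the unit ball. The accuracy becomes $\vep_0=2\vep/(LR)\le1/50$. Let
$n=\min\{d,\lfloor(48\vep_0)^{-2}\rfloor\}\ge1$, and choose $\varphi\in(0,\pi/4]$ with
$\sin2\varphi=48\vep_0\sqrt n$.

For $b\in\{\pm1\}^n$, the oracle prepares a uniform index $i\in\{1,\dots,n\}$ and a qubit in the uniform
superposition of $s=\pm1$. It then rotates the qubit by the angle $b_i\varphi$, so that
$\E[s\mid i]=b_i\sin2\varphi$. The stochastic gradient is $se_i$. For the value oracle we take $\xi=(i,s)$
and $F(x;\xi)=sx_i$. In both cases $f(x)=\frac{\sin2\varphi}n\sum_ib_ix_i$, and the oracles depend on $b$
only through the rotation.

The minimizer is $x^*=-\sum_ib_ie_i/\sqrt n$. For $x\in\X$,
\[
f(x)-f(x^*)=48\vep_0\big(1-\ip x{x^*}\big)\ge24\vep_0\|x-x^*\|^2 .
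\]
So the signs of an $\vep_0$-optimal point determine all but $n/24$ of the bits. For uniform $b$ and
$i$, the algorithm therefore guesses $b_i$ with error probability at most $1/3+1/24=3/8$.

Defer all measurements, and let $\psi_b$ be the state of the algorithm on input $b$. Let $b^{(i)}$ be
$b$ with bit $i$ flipped, and define
\[
\Gamma=\E_b\sum_{i=1}^n|\ip{\psi_b}{\psi_{b^{(i)}}}| .
\]
Initially $\Gamma=n$. Let $P_i$ project onto index $i$. The rotations for $b$ and $b^{(i)}$ agree outside
the range of $P_i$ and differ by at most $2\varphi$ in norm on it. The same holds for their inverses and
controlled versions. Thus one rotation changes the $i$-th overlap by at most
\[
2\varphi\|P_i\psi_b\|\,\|P_i\psi_{b^{(i)}}\|\le\varphi\big(\|P_i\psi_b\|^2+\|P_i\psi_{b^{(i)}}\|^2\big),
\]
and it changes $\Gamma$ by at most $2\varphi$. All other operations leave $\Gamma$ unchanged.

At the end, the total variation distance between the outputs on $b$ and $b^{(i)}$ is at least
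$1-2\cdot3/8=1/4$ on average. If this distance is $\tau$, the overlap is at most $\sqrt{1-\tau^2}$. By
concavity, $\Gamma\le n\sqrt{15}/4\le31n/32$. Hence the number of queries is at least $n/(64\varphi)$.
Since $\varphi\le\frac\pi4\sin2\varphi$, this is
$\Omega(\sqrt n/\vep_0)=\Omega(\min\{\sqrt d/\vep_0,\vep_0^{-2}\})$.\qed

\end{document}
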